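\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\TT}{\mathbf T}
\newcommand{\HH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
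\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{abstract}
We prove the conjecture of Hausel, Mereb and Wong on the mixed Hodge polynomials of generic wild character varieties. The result holds in every rank and genus, for any positive number of irregular poles with regular semisimple leading terms. The method descends from Elias and Hogancamp's computation of the homology of full twists.
\end{abstract}

\title{On the mixed Hodge polynomials of wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Wild character varieties parametrize the monodromy and Stokes data of meromorphic connections on a Riemann surface. Boalch \cite{Bo} constructed them as affine symplectic varieties. Their cohomology is far from pure, and a basic problem is to find the dimension of each weight in each degree.

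Hausel, Mereb and Wong \cite{HMW} counted the points of these varieties over finite fields when every irregular pole has a regular semisimple leading term. From the count they conjectured a formula for the full mixed Hodge polynomial in terms of Macdonald polynomials, and they tested it on rank two examples. In this paper we prove their conjecture (Theorem \ref{thm:main}).

The conjecture is the irregular counterpart of those of Hausel, Letellier and Rodriguez-Villegas \cite{HRV,HLRV} for tame character varieties, which are surveyed in \cite{Me3}. In the tame case the Poincar\'e polynomials were found by Schiffmann \cite{Sch} and Mellit \cite{Me1}, and the pure part for twisted character varieties by Schiffmann and Vasserot \cite{SV}. In the wild case there is a physical derivation of the formula \cite{DDP}. There is also a computation of motivic classes of irregular Higgs bundles \cite{FSS}, which does not see the weight filtration of the character variety. Our proof uses none of these results. It needs at least one irregular pole, and we do not treat ramified poles or leading terms with repeated eigenvalues.

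\subsection{Motivation from torus link homology}

The Stokes data at a pole of order $r+1$ are governed by the $r$-th power of the full twist braid. Elias and Hogancamp \cite{EH} computed the triply graded homology of the full twist in two steps. First they inserted categorified projectors, which absorb the neighbouring factors up to a shift. This presents the complex as an iterated extension of computable pieces. Then they showed by induction that all pieces have even homology, so that every connecting map vanishes. An identity in the Hecke algebra thereby becomes an identity of Poincar\'e series.

We apply this strategy to the whole monodromy relation of a surface. The weight and the cohomological degree play the part of two of the gradings on link homology. Corollary \ref{cor:links} shows that the series of \cite{EH} reappear in one special case.

\subsection{The formula}\label{ss:formula}

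Let $G=\mathrm{GL}_n$, with diagonal torus $T$, unitriangular subgroups $U$ and $U^-$, Borel subgroup $B=TU$ and Weyl group $W=S_n$. Put $N=\binom n2$. Fix a genus $g\ge0$, semisimple conjugacy classes $C_1,\dots,C_k$ with $k\geq 0$, and integers $r_1,\dots,r_m\ge1$ with $m\ge1$. Put $r=\sum r_j$. Let $X$ be the variety of solutions of
\begin{equation}\label{eq:rel}
\prod_{i=1}^g[A_i,A_i']\cdot c_1\cdots c_k\cdot\prod_{j=1}^m h_j\,\xi_jS_{j,1}\cdots S_{j,2r_j}\,h_j^{-1}=1,\qquad h_m=1.
\end{equation}
Here $A_i,A_i',h_j\in G$, $c_i\in C_i$ and $\xi_j\in T$. The Stokes matrix $S_{j,i}$ lies in $U$ for odd $i$ and in $U^-$ for even $i$.

The torus $\TT=T^m$ acts on $X$. The element $(s_j)$ conjugates $A_i,A_i',c_i$ by $s_m$, conjugates $S_{j,i}$ by $s_j$, and sends $h_j$ to $s_mh_js_j^{-1}$. The \emph{formal monodromy}
\[
\tau=(\xi_1,\dots,\xi_m)\colon X\to\TT
\]
is invariant. Its image lies in the hypersurface $\Sigma_0$ given by $\prod\det C_i\prod\det\xi_j=1$.

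A point $\xi\in\Sigma_0$ is \emph{generic} if, for $0<n'<n$, no choice of $n'$ eigenvalues from each $C_i$ and each $\xi_j$ has product $1$. Over the generic locus the map $\tau\colon X\to \Sigma_0$ is smooth and $\TT/\Gm$ acts freely \cite{Bo,HMW}. The \emph{wild character variety} is $M=\tau^{-1}(\xi)/\TT$ for generic $\xi$. It is smooth and affine, and if nonempty it has dimension
\[
d=(2g-2)n^2+\textstyle\sum_i\dim C_i+2N(m+r)+2 .
\]

Let $\mu^i$ be the partition formed by the eigenvalue multiplicities of $C_i$, and put $\mu^{k+1}=\dots=\mu^{k+m}=(1^n)$. Write $a,l$ for the arm and leg of a box, and $\tilde H_\lambda$ for the modified Macdonald polynomial. Define
\begin{align*}
\Omega(z,w)&=\sum_\lambda\ \prod_{\square\in\lambda}\frac{(z^{2a}w^{2l})^r\,(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\ \prod_{i=1}^{k+m}\tilde H_\lambda(\mathbf x_i;z^2,w^2),\\
\HH(z,w)&=(z^2-1)(1-w^2)\,\langle\log\Omega,h_\mu\rangle .
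\end{align*}
The pairing with $h_\mu$ extracts the coefficient of $\prod_i\mathbf x_i^{\mu^i}$. This monomial is multilinear in the last alphabet. Hence the plethystic logarithm and the signs $(-1)^{r|\lambda|}$ used in \cite{HMW} lead to the same function $\HH$.

\begin{theorem}[The Hausel--Mereb--Wong conjecture]\label{thm:main}
For every generic $\xi$,
\[
\sum_{i,j}\dim\gr^W_iH^j_c(M)\,\mathsf q^{i/2}\,\mathsf t^j=(\mathsf q\mathsf t^2)^{d/2}\,\HH\big(\mathsf q^{-1/2},-\mathsf t\,\mathsf q^{1/2}\big).
\]
\end{theorem}

\subsection{The method, at the level of functions}

Counting solutions of \eqref{eq:rel} over a finite field amounts to convolving class functions on $G$ and evaluating at $1$. Insert the central idempotent of the unipotent character $\chi_\lambda$. It absorbs each factor up to a scalar. A handle contributes a product over hooks, a puncture contributes a specialized Macdonald polynomial, and a full twist contributes a monomial. The sum over $\lambda$ counts the points of $X$. An inclusion--exclusion over reducible solutions then isolates the generic fibre of $\tau$, and this produces the logarithm. The outcome is the case $\mathsf t=-1$ of Theorem \ref{thm:main}, which is the theorem of \cite{HMW}.

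\subsection{The method, at the level of complexes}

We compute one bigraded vector space in two ways. Let $E$ be the universal ind-unipotent local system on $\TT$, and put
\[
\Phi(X)=H^*_\TT(X,\tau^*E).
\]
This is an analogue of the $y$-ified link homology of Gorsky and Hogancamp \cite{GH}. Categorified idempotents give a filtration of $\Phi(X)$ indexed by partitions, and its pieces are the terms of $\Omega$ (Theorem \ref{thm:A}). The reducible solutions give a second description, by products of cohomologies of wild character varieties (Theorem \ref{thm:B}).

In both cases the main point is that nothing cancels. For the first filtration in genus zero, this is the parity argument of \cite{EH}. In higher genus there are odd classes, and we use instead that all pieces are local cohomology sheaves of the same codimension. For the second description we argue by induction on the rank.

Several ideas come from elsewhere. Projectors indexed by partitions which diagonalize the full twist appear in \cite{EH2}, and their relation to Hilbert schemes was proposed in \cite{GNR}. Ben-Zvi, Gunningham and Nadler \cite{BGN} proposed computing the homology of character varieties from character sheaves. Our two main tools are the formality theorem of Ho and Li \cite{HL2} and Haiman's theorems on the Procesi bundle \cite{Ha1,Ha2}. Other sources are credited where they are used.

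\subsection{Organization}

In \S\ref{sec:back} we recall character sheaves and their relation to the Hilbert scheme. In \S\ref{sec:diag} we construct the projectors and obtain the first formula for $\Phi(X)$. In \S\ref{sec:res} we obtain the second formula and deduce Theorem \ref{thm:main}. Consequences are collected in \S\ref{sec:num}, and small cases in the appendix.

\subsection{Notation}

Only finitely many varieties and maps occur in the proof. We spread them out and reduce modulo a large prime. We do this so as to preserve the genericity conditions, the smoothness statements above, and the weight-graded cohomology of $M$. From now on coefficients are $\kk=\overline{\mathbb Q}_\ell$, weights are Frobenius weights, and the finite field is enlarged when needed.

If $V^{j,i}$ denotes the part of $V$ of degree $j$ and weight $i$, we put
\[
\ch V=\sum\dim V^{j,i}\,(-z)^jw^{j-i},\qquad q=z^2,\qquad t=w^2 .
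\]
This series determines every $\dim V^{j,i}$. The character of a complex is that of its cohomology. Monomials also denote shifts, so that $q=[-2](-1)$, $t=(1)$ and $qt=[-2]$. The shift $[-1]$ multiplies characters by $-zw$. We write $f_\lambda=\prod_{\square\in\lambda}q^at^l$, and $V_\lambda$ for the irreducible representation of $W$, with $V_{(n)}$ trivial. All sheaf functors are derived.

\section{Background and tools}\label{sec:back}

\subsection{Convolution}

We use the graded sheaves of Ho and Li \cite{HL1}. They form a six functor formalism which receives a functor from mixed complexes. The complex $\Hom$ between two mixed complexes computes their geometric Ext groups, graded by weight.

Let $\cD$ be the ind-completion of the category of constructible graded sheaves on the adjoint quotient $G/G$. Define $K*K'$ and $K*_!K'$ as the $*$- and $!$-pushforwards of $K\boxtimes K'$ along multiplication. Both products are commutative up to isomorphism, and their unit is the skyscraper $\delta$ at $1$. Put $\eps=\Hom(\delta,-)$. For constructible $K$, let $K^\vee$ be the pullback under inversion of the Verdier dual $\mathbb DK$, taken on the variety $G$. Then
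\begin{equation}\label{eq:adj}
\Hom(K'',K*K')\cong\Hom(K^\vee*_!K'',K').
\end{equation}
The same holds for sheaves which are equivariant only under conjugation by a subgroup.

We write $\Av$ for the right adjoint of the functor which restricts equivariance from $G$ to a subgroup. It satisfies $\Av(H)*K\cong\Av(H*K)$ for $K\in\cD$. For a parabolic subgroup it is a proper pushforward. On $B$-equivariant complexes, averaging from $T$ and averaging from $B$ agree.

\subsection{The unipotent local system}

On a torus $T'$, let $E_1$ be the universal extension of the constant local system $H^1(T')$ by $\kk$. Put $E_p=\Sym^pE_1$ and $E=\varinjlim E_p$. The formation of $E$ commutes with products of tori, and $\RG(T',E)=\kk$. Consequently, if $\Sigma$ is a coset of a subtorus of codimension $b$, then $\RG(\Sigma,E)$ is concentrated in degree zero and
\begin{equation}\label{eq:E}
\ch H^0(\Sigma,E)=(1-t^{-1})^{-b}.
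\end{equation}

\subsection{Character sheaves}

Let $\Spr=\bigoplus_\nu V_\nu\otimes\Spr_\nu$ be the pushforward of $\kk$ along $G\times_BB\to G$, normalized so that $\Spr_{(n)}=\kk_G$. Let $\cC\subset\cD$ be the subcategory it generates under shifts and colimits. Let $\Gamma\colon\cD\to\cC$ be the right adjoint of the inclusion.

For $\mathrm{GL}_n$ the $\Spr_\nu$ are all the unipotent character sheaves, and the trace of Frobenius on $\Spr_\nu$ is the unipotent character $\chi_\nu$ \cite{Lu}. In particular $\Av(H)\in\cC$ for every $B$-biequivariant complex $H$ on $G$.

\begin{theorem}[Ho--Li \cite{HL2}]
The graded dg algebra $\End(\Spr)$ is formal. Its cohomology is
\[
\Lambda=H^*(BT\times T)\rtimes W=\kk[x_1,\dots,x_n,\theta_1,\dots,\theta_n]\rtimes W,
\]
where $x_i$ has degree $2$ and weight $2$, and $\theta_i$ has degree $1$ and weight $2$. Thus $\Hom(\Spr,-)$ identifies $\cC$ with the category of graded dg $\Lambda$-modules.
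\end{theorem}

Call a module \emph{pure} if its cohomology in each degree $j$ has weight $j$. Regrade by degree minus weight. Then $\Lambda$ lies in nonpositive degrees, its degree zero part is $\kk[x]\rtimes W$, and the pure modules form the heart of the standard $t$-structure. We obtain the following principle.

\begin{lemma}\label{lem:pure}
If $\Hom(\Spr,K)$ is pure, then $\Gamma K$ is determined by the cohomology of $\Hom(\Spr,K)$ as a $\kk[x]\rtimes W$-module. Likewise, a continuous linear functor from $\cC$ to graded complexes, whose value on $\Spr$ is pure, is determined by the cohomology of that value as a $\kk[x]\rtimes W$-module.\qed
\end{lemma}

Let $\cU\subset G$ be the unipotent variety. It is rationally smooth, so $\mathbb D\kk_\cU=q^{-2N}\kk_\cU$.

\begin{lemma}\label{lem:table}
Let $C$ be a semisimple class with multiplicities $\nu$. As $\kk[x]\rtimes W$-modules,
\begin{gather*}
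\Hom(\Spr,\kk_C)=q^{\frac12\dim C-N}\,\kk[x]\otimes\Ind_{S_\nu}^W\sgn,\qquad \eps(\Spr)=q^{N+n}\,\kk[x]\otimes\sgn,\\
\Hom(\Spr,\kk_\cU)=\kk[x],\qquad \Hom(\kk_\cU,\Spr)=q^n\,\kk[x],\qquad H^*_G(\Spr|_1)=\kk[x].
\end{gather*}
\end{lemma}

\begin{proof}
Let $c\in C$ have centralizer $L$. The flags fixed by $c$ form a union of flag varieties of $L$, with $L$-equivariant cohomology $\Ind_{S_\nu}^W\kk[x]$. The first module is its dual over $H^*(BL)=\kk[x]^{S_\nu}$. The dual of $\kk[x]$ over this ring is free over $\kk[x]$ on the inverse of the product of the positive roots of $L$. This gives the first formula, and $c=1$ also gives the last one.

The preimage of $\cU$ in $G\times_BB$ is smooth of codimension $n$, with equivariant cohomology $\kk[x]$. So $\Hom(\kk_\cU,\Spr)=q^n\kk[x]$. The generator is $W$-invariant because it comes from the summand $\kk_G$. The two remaining formulas follow by duality, since $\mathbb D\Spr=q^{-n^2}\Spr$.
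\end{proof}

\subsection{The Hilbert scheme}\label{ss:hilb}

Let $\Hilb$ be the Hilbert scheme of $n$ points in the plane over $\kk$. It has an action of $\Gm^2$, for which the coordinates $x,y$ have weights $q,t$. Put $\mathsf A=\kk[x_1,\dots,x_n,y_1,\dots,y_n]\rtimes W$. We use the following results \cite{Ha1,Ha2,BKR}.

The structure sheaf of the isospectral Hilbert scheme pushes forward to a vector bundle $\cP$ on $\Hilb$, with an action of $\mathsf A$. The functor $\RG(\cP\otimes-)$ is an equivariant equivalence onto the derived category of $\mathsf A$-modules, with inverse $\cP^\vee\otimes_{\mathsf A}-$. At the monomial ideal $I_\lambda$, the fibre of $\cP$ has Frobenius character $\tilde H_\lambda(q,t)$. The sign component of $\cP$ is $\cO(1)$, with fibre $f_\lambda$. The cotangent space $\mathfrak t_\lambda$ at $I_\lambda$ has weights
\begin{equation}\label{eq:wts}
q^{a+1}t^{-l},\qquad q^{-a}t^{l+1}\qquad(\square\in\lambda).
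\end{equation}

Let $Z\subset\Hilb$ consist of the subschemes supported on the line $y=0$. It is the union of the attracting cells $Z_\lambda\cong\mathbb A^n$ for the antidiagonal $\Gm$ \cite[Chapter 7]{Na}. The cell $Z_\lambda$ consists of the ideals $I$ for which $y$ acts on $\kk[x,y]/I$ with Jordan type $\lambda'$. So its closure meets only cells $Z_\kappa$ with $\kappa\trianglerighteq\lambda$. Fix a total order $\prec$ on partitions of $n$ in which more dominant partitions come first. Then $Z_{\preceq\lambda}$ and $Z_{\prec\lambda}$ are closed.

Choose an invariant affine neighbourhood $j_\lambda\colon Y_\lambda\hookrightarrow\Hilb$ of $I_\lambda$ which misses $Z_{\prec\lambda}$. It contains $Z_\lambda$ as a closed subset. After shrinking it, we may assume two more things.
\begin{itemize}
\item The isotypic components of $\cP$ are equivariantly trivial on $Y_\lambda$.
\item There are homogeneous \'etale coordinates $\varphi_1,\dots,\varphi_{2n}$ on $Y_\lambda$ with the weights \eqref{eq:wts}. Those of the first kind identify $Z_\lambda$ with $\mathbb A^n$, and those of the second kind cut it out.
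\end{itemize}

We read the weights $q,t$ as shifts. Then $\cO$ becomes a sheaf of graded dg algebras with zero differential on the invariant open sets. Let $\cQ$ be the derived category of quasi-coherent dg $\cO$-modules supported on $Z$. The equivalence below is that of \cite{HL2}. We spell it out in order to fix the normalization.

\begin{prop}\label{prop:dict}
There is an equivalence $\cC\simeq\cQ$ with the following properties.
\begin{enumerate}
\item $\Spr_\nu$ goes to a shift of $\cS_\nu=(\cP^\vee\otimes^{\mathrm L}_{\kk[y]}\kk\otimes V_\nu)^W$.
\item If $\Hom(\Spr,K)=q^{-N}\kk[x]\otimes V\otimes\sgn$, then $\Gamma K$ goes to $\RG_Z\big((\cP^\vee\otimes V)^W\big)$.
\item $\eps$ becomes $\RG(\Hilb,\cO(1)\otimes-)[-n]$.
\end{enumerate}
\end{prop}

\begin{proof}
The module $\mathsf A/(y)$ is a compact generator of the $y$-torsion dg $\mathsf A$-modules, and its endomorphism algebra is $\Lambda$. So $\cC$ is equivalent to the category of these modules, by an equivalence sending $\Spr$ to $q^Nt^{-n}(\mathsf A/(y))[-n]$. Now apply $\cP^\vee\otimes_{\mathsf A}-$, with its two gradings read as shifts. This functor is linear over $\kk[y]^W$, so it carries torsion modules onto $\cQ$. This gives (1).

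The Koszul complex gives
\[
\Hom_{\mathsf A}(\mathsf A/(y),\kk[x,y]\otimes V)=t^{-n}\,\kk[x]\otimes V\otimes\sgn[-n],
\]
so (2) follows from Lemma \ref{lem:pure}. The functor in (3) takes the sign component of an $\mathsf A$-module and shifts it by $[-n]$. Its value on $\Spr$ is $q^{N+n}\kk[x]\otimes\sgn$. So (3) follows from Lemmas \ref{lem:pure} and \ref{lem:table}.
\end{proof}

\section{Diagonalizing the monodromy relation}\label{sec:diag}

In this section we construct projectors $e_\lambda$ and show that they absorb each factor of \eqref{eq:rel}. We never need the equivalence of Proposition \ref{prop:dict} to be monoidal.

\subsection{The projectors}

Let $\cC_{\preceq\lambda}$ be generated by the $\Spr_\nu$ with $\nu\preceq\lambda$, and let $\Gamma_{\preceq\lambda}$ be the right adjoint of its inclusion in $\cD$. Define $\Gamma_{\prec\lambda}$ in the same way.

\begin{defn}
Let $\Gamma_\lambda$ be the cone of $\Gamma_{\prec\lambda}\to\Gamma_{\preceq\lambda}$, and put $e_\lambda=\Gamma_\lambda\delta$.
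\end{defn}

\begin{lemma}\label{lem:ideal}
The functors $\Gamma$, $\Gamma_{\preceq\lambda}$ and $\Gamma_\lambda$ commute with $K*-$ for every $K\in\cD$. In particular $\Gamma_\lambda\cong e_\lambda*-$ and $e_\lambda*e_\lambda\cong e_\lambda$.
\end{lemma}

\begin{proof}
We may assume that $K$ is constructible. It suffices to show that $K*-$ and $K*_!-$ always preserve $\cC_{\preceq\lambda}$. Indeed, \eqref{eq:adj} then shows that $K*-$ also preserves its right orthogonal.

Let $P$ be a parabolic subgroup with blocks $\nu$. Then $\Spr_\nu$ is a summand of $\Av(\kk_P)$. Either convolution of $K$ with $\kk_P$ is $P$-biequivariant. So we need only show that $\Av(H)$ is built from the $\Spr_\kappa$ with $\kappa\trianglerighteq\nu$, when $H$ is the intersection complex of a $P$-double coset.

This complex is pure, and geometrically it is a sum $\bigoplus\Spr_\kappa\otimes R_\kappa$ with pure multiplicity complexes $R_\kappa$. Over any finite field $\mathbb F$, its trace function at $s\in G(\mathbb F)$ is the trace of $s$, composed with an intertwiner, on $\kk[(G/P)(\mathbb F)]$. This is a combination of the $\chi_\kappa$ with $\kappa\trianglerighteq\nu$. For every other $\kappa$, all powers of Frobenius have alternating trace zero on $R_\kappa$. Purity forces $R_\kappa=0$.
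\end{proof}

\begin{prop}\label{prop:local}
Under $\cC\simeq\cQ$, the functor $\Gamma_\lambda$ becomes $j_{\lambda*}\RG_{Z_\lambda}j_\lambda^*$. We have $e_\lambda=j_{\lambda*}\cH^n_{Z_\lambda}(\cO)[-n]$, and
\begin{equation}\label{eq:eps}
\ch\eps(e_\lambda)=\prod_{\square\in\lambda}\frac{q^{2a+1}}{(1-q^{a+1}t^{-l})(1-q^at^{-l-1})}=\prod_{\square\in\lambda}\frac1{(q^{-a-1}-t^{-l})(q^{-a}-t^{-l-1})},
\end{equation}
expanded in powers of $q$ and $t^{-1}$.
\end{prop}

\begin{proof}
We must show that $\cC_{\preceq\lambda}$ consists of all objects supported on $Z_{\preceq\lambda}$. Since $Z$ has codimension $n$, the sequence $y_1,\dots,y_n$ is regular on $\cP^\vee$. So $\cS_\nu$ is a Cohen--Macaulay sheaf of dimension $n$, and its support is a union of cell closures.

Consider the point of $Z_\kappa$ which is a disjoint union of vertical subschemes of lengths $\kappa'_1,\kappa'_2,\dots$. \'Etale locally near it, the local description of the isospectral scheme in \cite{Ha1} gives
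\[
\cP=\Ind_{S_{\kappa'}}^W\big(\cO\otimes_{\kk[y]^{S_{\kappa'}}}\kk[y]\big).
\]
Here the map to $\operatorname{Spec}\kk[y]^{S_{\kappa'}}$ is smooth with zero fibre $Z_\kappa$. So near this point $\cS_\nu$ is a vector bundle on $Z_\kappa$, whose rank is the multiplicity of $V_\nu$ in $\Ind_{S_{\kappa'}}^W\sgn$. That multiplicity is zero unless $\kappa\trianglerighteq\nu$, and it is one for $\kappa=\nu$.

Hence $\cS_\lambda$ is supported on $Z_{\preceq\lambda}$. Its restriction to $Y_\lambda$ has no embedded points, so it is a Cohen--Macaulay module of rank one over $\cO_{Z_\lambda}$. It is therefore a shift of $\cO_{Z_\lambda}$, which generates the complexes on $Y_\lambda$ supported on $Z_\lambda$. Induction along $\prec$ proves the first statement.

By Lemma \ref{lem:table} and Proposition \ref{prop:dict}(2) we have $\Gamma\delta=\RG_Z\cO$. This gives $e_\lambda$. Then $\eps(e_\lambda)=(qt)^nf_\lambda\,H^n_{Z_\lambda}(Y_\lambda,\cO)$, and \eqref{eq:eps} follows from \eqref{eq:wts}.
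\end{proof}

\begin{defn}
An object $K\in\cD$ is \emph{absorbed} if for every $\lambda$ there is a finite-dimensional bigraded space $R_\lambda$ with $e_\lambda*K\cong R_\lambda\otimes e_\lambda$. We call $\ch R_\lambda$ its \emph{eigenvalue} at $\lambda$.
\end{defn}

A convolution of absorbed objects is absorbed, and the eigenvalues multiply.

\begin{cor}\label{cor:tame}
Let $C$ be a semisimple class with multiplicities $\nu$. Then $\kk_C$ and $\kk_\cU$ are absorbed, with respective eigenvalues
\[
q^{\frac12\dim C}\langle\tilde H_\lambda(q^{-1},t^{-1}),h_\nu\rangle\qquad\text{and}\qquad q^Nf_\lambda^{-1}.
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:table} and Proposition \ref{prop:dict}(2), their projections to $\cC$ come from the vector bundles $q^{\frac12\dim C}(\cP^\vee)^{S_\nu}$ and $q^N\cO(-1)$. These are trivial on $Y_\lambda$.
\end{proof}

\subsection{The full twist}

For $\rho\ge0$ and a local system $\mathcal E$ on $T\subset G$, put
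\[
H_\rho(\mathcal E)=\mathcal E*\kk_U*(\kk_{U^-}*\kk_U)^{*\rho},\qquad K_\rho=\Av H_\rho(E).
\]
For $\rho\ge1$, the object $K_\rho$ is the pushforward of $E$ along
\begin{equation}\label{eq:pole}
G\times_T\big(T\times(U\times U^-)^\rho\big)\to G,\qquad (h,\xi,S)\mapsto h\xi S_1\cdots S_{2\rho}h^{-1}.
\end{equation}
Indeed, the last factor $U$ in $H_\rho$ can be moved into $h$ and $S_1$ by a change of variables, and it is contractible.

Let $\cH$ be the thick subcategory of conjugation $T$-equivariant complexes on $G$ generated by the constructible $B$-biequivariant ones. It contains each $H_\rho(E_p)$, so $K_\rho\in\cC$. It is stable under duality, inversion, and convolution with constructible objects of $\cD$.

The next lemma lets us replace a full twist by the unipotent variety. For functions this is an identity of Kawanaka \cite{Ka}. Categorical forms of it are due to Bezrukavnikov and Tolmachov \cite{BT}; see also Trinh \cite{Tr}. We give a direct proof of the form we need.

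\begin{lemma}\label{lem:kaw}
There is an isomorphism $\Hom_T(H,\kk_\cU)\cong\Hom_T(H,\kk_{U^-})$, natural in $H\in\cH$.
\end{lemma}

\begin{proof}
Put $H'=\mathbb DH$. By Lemmas \ref{lem:pure} and \ref{lem:table}, the functor $\Hom(\kk_\cU,-)$ on $\cC$ is $q^n$ times the equivariant stalk at $1$. Since averaging from $B$ is proper,
\[
\Hom_T(\kk_\cU,H')=\Hom(\kk_\cU,\Av H')\cong q^n\,\RG_T(H'|_1).
\]
The subgroup $U^-$ is transverse to the cosets of $B$ and has codimension $N+n$. A cocharacter of $T$ contracts it to $1$. Hence
\[
\Hom_T(\kk_{U^-},H')\cong q^{N+n}\,\RG_T(U^-,H')\cong q^{N+n}\,\RG_T(H'|_1).
\]
Now dualize, using $\mathbb D\kk_\cU=q^{-2N}\kk_\cU$ and $\mathbb D\kk_{U^-}=q^{-N}\kk_{U^-}$. Both sides of the lemma become $q^{2N+n}\RG_T(H'|_1)$.
\end{proof}

\begin{prop}\label{prop:wild}
We have $K_{\rho+1}\cong K_\rho*\kk_\cU$. The object $K_\rho$ is absorbed, with eigenvalue
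\[
q^{N(\rho+1)}f_\lambda^{-\rho}\,\langle\tilde H_\lambda(q^{-1},t^{-1}),h_1^n\rangle .
\]
\end{prop}

\begin{proof}
Put $H=H_\rho(E_p)$ and let $K\in\cD$ be constructible. The complex $H^\vee*_!K$ lies in $\cH$, so it is right $U$-equivariant. By \eqref{eq:adj} and Lemma \ref{lem:kaw},
\begin{align*}
\Hom\big(K,\Av(H*\kk_{U^-}*\kk_U)\big)&\cong\Hom_T(H^\vee*_!K,\kk_{U^-})\\
&\cong\Hom_T(H^\vee*_!K,\kk_\cU)\cong\Hom\big(K,\Av(H)*\kk_\cU\big).
\end{align*}
This is natural in $K$ and $p$, which proves the first claim.

The object $K_0$ is filtered with subquotients $\Spr\otimes\Sym^pH^1(T)$. The resulting spectral sequence for $\Hom(\Spr,K_0)$ begins with the Koszul complex for the free action of the exterior algebra $H^*(T)$ on $\Lambda$. So $\Hom(\Spr,K_0)$ is the pure module $\kk[x]\otimes\kk[W]$. By Proposition \ref{prop:dict}(2), $K_0=q^N\RG_Z\cP^\vee$. The second claim now follows from Corollary \ref{cor:tame}.
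\end{proof}

\subsection{The handle}

Let $K_\circ$ be the pushforward of $\kk$ along the commutator map $G\times G\to G$.

\begin{prop}\label{prop:handle}
The object $K_\circ$ is absorbed, with eigenvalue
\[
q^{n^2}\prod_{\square\in\lambda}(z^{-2a-1}-w^{-2l-1})^2.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the handle comes from the identity functor.}
For compact $K,K'\in\cC$ we have $\eps(K*K')=\Hom(K^\vee,K')$ by \eqref{eq:adj}. The functor $K\mapsto K^\vee$ is an anti-equivalence of the compact objects. So this pairing makes $\cC$ self-dual over graded complexes. It identifies $\cC\otimes\cC$ with the continuous linear endofunctors of $\cC$, by sending $K\boxtimes K'$ to $K\otimes\eps(K'*-)$. Convolution defines a functor $\conv\colon\cC\otimes\cC\to\cC$. By construction, $\eps\circ\conv$ is the trace of an endofunctor.

By the K\"unneth formula, $\cC\otimes\cC$ is the category $\cC$ of the group $G\times G$. The projection $\Gamma^{(2)}$ onto it sends $\delta\boxtimes\delta$ to $\Gamma\delta\boxtimes\Gamma\delta$. The proof of Lemma \ref{lem:ideal}, with $P$ a Borel subgroup, applies to $G\times G$. It gives
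\[
\Gamma^{(2)}D\cong(\Gamma\delta\boxtimes\delta)*D*(\delta\boxtimes\Gamma\delta).
\]
The functor $\conv$ extends to all sheaves $D$ on $G/G\times G/G$, as pushforward along multiplication. Associativity then gives $\conv\Gamma^{(2)}D\cong\Gamma\conv D$.

Let $D$ be the pushforward of $\mathbb D\kk_G=q^{-n^2}\kk_G$ along the map $s\mapsto(s,s^{-1})$ from $G/G$ to $G/G\times G/G$. Then $\Hom(K\boxtimes K',D)=\Hom(K,K'^\vee)$, so $\Gamma^{(2)}D$ is the identity functor. By base change, $\conv D=q^{-n^2}K_\circ$. Convolving with $e_\lambda$, we get
\[
e_\lambda*K_\circ\cong q^{n^2}\conv(\Gamma_\lambda).
\]

\emph{Step 2: a Koszul resolution.}
Let $\mathcal K$ be the Koszul complex on $Y_\lambda\times Y_\lambda$ of the functions $\varphi_i\otimes1-1\otimes\varphi_i$. Their zero scheme is the disjoint union of the diagonal and a part which misses $Z_\lambda\times Z_\lambda$. So $\RG_{Z_\lambda\times Z_\lambda}\mathcal K$ is the integral kernel of $\Gamma_\lambda$.

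By Propositions \ref{prop:dict}(3) and \ref{prop:local}, the kernel $\RG_{Z_\lambda\times Z_\lambda}\cO$ corresponds to $f_\lambda^{-1}(e_\lambda\boxtimes e_\lambda)[n]$. Therefore $\conv(\Gamma_\lambda)$ is a finite iterated extension of shifts of $e_\lambda$, with total multiplicity space
\[
R=f_\lambda^{-1}\bigoplus_i\textstyle\bigwedge^i\mathfrak t_\lambda[n+i].
\]
By \eqref{eq:wts},
\[
\ch R=\prod_{\square}\frac{(1-z^{2a+1}w^{-2l-1})(1-z^{-2a-1}w^{2l+1})}{-z^{2a+1}w^{2l+1}}=\prod_\square(z^{-2a-1}-w^{-2l-1})^2 .
\]

\emph{Step 3: the extension splits.}
The trace of an integral functor is the cohomology of the restriction of its kernel to the diagonal. The differential of $\mathcal K$ vanishes there. So $\eps(\conv\Gamma_\lambda)$ has the same character as $R\otimes\eps(e_\lambda)$. These spaces are finite-dimensional in each bidegree, so every connecting map in the extension induces zero on the cohomology of $\eps$.

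The cohomology of $\End(e_\lambda)$ is the graded completion of $\cO(Y_\lambda)$ along $Z_\lambda$. This ring acts faithfully on $H^n_{Z_\lambda}(Y_\lambda,\cO)$, and hence on the cohomology of $\eps(e_\lambda)$. By induction on the length of the extension, every connecting map is zero.
\end{proof}

\subsection{Assembling the pieces}

\begin{lemma}\label{lem:deg}
If $K\in\cC$ is absorbed with multiplicity spaces $R_\lambda$, then
\[
\ch\eps(K)=\sum_\lambda\ch R_\lambda\cdot\ch\eps(e_\lambda).
\]
\end{lemma}

\begin{proof}
Regard $K$ as an object of $\cQ$. The total cohomology sheaf of $\Gamma_\lambda K$ is a sum of shifts of $\mathcal L_\lambda=j_{\lambda*}\cH^n_{Z_\lambda}(\cO)$. The sheaf $\mathcal L_\lambda$ is supported on the closure of $Z_\lambda$. The support of any nonzero local section of it contains the generic point of $Z_\lambda$. All cells have dimension $n$, so there are no nonzero maps from $\mathcal L_\lambda$ to an iterated extension of shifts of the $\mathcal L_\kappa$ with $\kappa\ne\lambda$.

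By induction along $\prec$, the connecting map of the triangle $\Gamma_{\prec\lambda}K\to\Gamma_{\preceq\lambda}K\to\Gamma_\lambda K$ therefore vanishes on cohomology sheaves. So the cohomology sheaf of $K$ is an iterated extension of those of the $\Gamma_\lambda K$. These are pushed forward from affine open sets, so they have no higher cohomology after twisting by $\cO(1)$. The \v Cech spectral sequence for $\eps(K)$ thus has a single column, and the formula follows.
\end{proof}

\begin{remark}
By \eqref{eq:eps}, $\eps(e_\lambda)$ has even cohomology. In genus zero the spaces $R_\lambda$ used below are even as well. In that case Lemma \ref{lem:deg} is exactly the parity principle of \cite{EH}.
\end{remark}

\begin{theorem}\label{thm:A}
We have $\ch\Phi(X)=z^{d-2}\,\langle\Omega(z^{-1},w^{-1}),h_\mu\rangle$.
\end{theorem}

\begin{proof}
Put $K=K_\circ^{*g}*\kk_{C_1}*\dots*\kk_{C_k}*K_{r_1}*\dots*K_{r_m}$. It lies in $\cC$ by Lemma \ref{lem:ideal}. It is the pushforward of $E$ from the product of $G^{2g}$, the $C_i$ and the spaces \eqref{eq:pole}, along the map given by the left side of \eqref{eq:rel}. This map is smooth, because $T\times U\times U^-\to G$ is an open immersion. Its fibre over $1$, modulo $G$, is the stack $X/\TT$. So $\eps(K)$ has cohomology $q^{n^2}\Phi(X)$.

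Now apply Lemma \ref{lem:deg}, together with \eqref{eq:eps}, Corollary \ref{cor:tame} and Propositions \ref{prop:wild} and \ref{prop:handle}. The exponent of $q$ in front of the sum is
\[
(g-1)n^2+\tfrac12\textstyle\sum\dim C_i+N(m+r)=\tfrac12(d-2).\qedhere
\]
\end{proof}

\section{Resolving the formal monodromy}\label{sec:res}

We now compute $\Phi(X)=H^*(\TT,F\otimes E)$ from the complex $F$, defined as the pushforward of $\kk$ along $\tau\colon X/\TT\to\TT$.

Solving \eqref{eq:rel} for $\xi_mS_{m,1}S_{m,2}$ embeds $X$ as an open subset of
\begin{equation}\label{eq:open}
G^{2g}\times\textstyle\prod C_i\times(G\times T)^{m-1}\times(U\times U^-)^{r-1}.
\end{equation}
So the affine variety $X$ is smooth, of dimension $d-2+2mn$.

\subsection{Permuting the eigenvalues}

The following is a special case of the braiding of Stokes data \cite{Bo}.

\begin{lemma}\label{lem:braid}
Every $\sigma\in W^m$ lifts to an automorphism of $X$ which covers $\sigma$ on $\TT$ and twists the $\TT$-action by $\sigma$.
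\end{lemma}

\begin{proof}
We may assume that $\sigma$ is the reflection in a simple root $\alpha$ at the pole $j$. Let $L_\alpha$ be the corresponding Levi subgroup. Collect the components of the Stokes matrices in the root subgroups $U_{\pm\alpha}$ on the left. This gives new coordinates
\[
\xi S_1\cdots S_{2r_j}=\xi u_1\cdots u_{2r_j}\,S'_1\cdots S'_{2r_j}.
\]
The $u_i$ lie alternately in $U_\alpha$ and $U_{-\alpha}$. The $S_i'$ lie alternately in two unipotent radicals normalized by $L_\alpha$.

Conjugation by $p=\sigma\xi u_1^{-1}\xi^{-1}\in L_\alpha$ carries $\xi u_1\cdots u_{2r_j}$ to $\sigma\,\xi u_2\cdots u_{2r_j}(\xi u_1\xi^{-1})\,\sigma^{-1}$. This is a word of the same shape, with $\sigma(\xi)$ in place of $\xi$. Conjugate the $S_i'$ by $p$ too, and replace $h_j$ by $h_jp^{-1}$. If $j=m$, conjugate the whole relation by $p$ to restore $h_m=1$. These substitutions are invertible and have the required equivariance.
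\end{proof}

\subsection{Splittings}

The coordinates of $\TT$ are indexed by $[m]\times[n]$. For a set partition $\Pi$ of this set, let $\TT_\Pi$ be the subtorus on which the product of the coordinates in each block is $1$. Its cocharacter lattice is spanned by the differences of two basis vectors in the same block. Call $\Pi$ \emph{balanced} if each block $I$ has the same number $n_I$ of elements in every row $\{j\}\times[n]$.

\begin{defn}
A \emph{splitting} $\gamma$ is a balanced $\Pi$, together with a distribution of the multiset of eigenvalues of each $C_i$ among the blocks, in which $I$ receives $n_I$ eigenvalues. It is \emph{proper} if there are at least two blocks.
\end{defn}

Each block of $\gamma$ defines data of rank $n_I$, with the same $g$ and $r_j$. We write $X_I,F_I,M_I,d_I$ for the associated objects. Put $X_\gamma=\prod X_I$ and $F_\gamma=\boxtimes F_I$. The complex $F_\gamma$ is supported on a coset $\Sigma_\gamma$ of $\TT_\Pi$. A point of $\Sigma_0$ is generic exactly when it lies in no $\Sigma_\gamma$ with $\gamma$ proper.

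Call $\Pi$ \emph{standard} if its blocks have the form $[m]\times(\text{interval})$. Suppose that this is the case, and let $P\supset B$ be the corresponding parabolic, with Levi $L$. Take a cocharacter of the centre of $L$ with attracting subgroup $P$, and embed it diagonally in $\TT$. It acts on all matrices in \eqref{eq:rel} by conjugation. Its fixed locus is the disjoint union of the $X_\gamma$ over the splittings with partition $\Pi$. Its attracting locus is the closed subvariety $\bigsqcup X_\gamma^+$ on which all matrices lie in $P$.

Each $X^+_\gamma\to X_\gamma$ is an affine space bundle, and $\tau$ is constant on its fibres. By \eqref{eq:open}, the normal weights of $X_\gamma$ are symmetric under negation. So $X^+_\gamma$ has codimension $c_\gamma$, where
\begin{equation}\label{eq:codim}
2c_\gamma=\dim X-\dim X_\gamma=(d-2)-\textstyle\sum_I(d_I-2).
\end{equation}
The Gysin map of $X_\gamma^+$ and restriction to $X_\gamma$ give morphisms
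\[
\iota_\gamma\colon q^{c_\gamma}F_\gamma\to F,\qquad \pi_\gamma\colon F\to F_\gamma .
\]
The composite $\pi_\gamma\iota_\gamma$ is multiplication by the equivariant Euler class of the repelling normal bundle. If $\gamma'\neq\gamma$ has the same partition, then $\pi_\gamma\iota_{\gamma'}=0$, because $X_\gamma$ misses $X_{\gamma'}^+$.

For any other balanced $\Pi$, we fix an automorphism from Lemma \ref{lem:braid} which makes it standard. We define $\iota_\gamma$ and $\pi_\gamma$ by transport along this automorphism.

\subsection{The constituents}

By a \emph{constituent} of a complex we mean a geometric composition factor of one of its perverse cohomology sheaves. The \emph{multiplicity} of $\kk_\Sigma$ records the shift and the weight of each of its occurrences. The stratifications in the next proof follow Deodhar \cite{De} and Mellit \cite{Me2}.

\begin{prop}\label{prop:const}
Up to shift, every constituent of $F$ is a constant sheaf on a coset of some $\TT_\Pi$ with $\Pi$ balanced. For each such $\Pi$, sum the maps $\iota_\gamma$ over the splittings with partition $\Pi$. Then no constituent of the cone of this sum has a coset of $\TT_\Pi$ as its support.
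\end{prop}

\begin{proof}
The cone is the pushforward of $\kk$ from the complement of $\bigsqcup X_\gamma^+$, modulo $\TT$. The equivariant pushforward is built from shifts of the ordinary one, by the Leray spectral sequence over $B\TT$. Since $X$ is smooth, duality lets us work with $\tau_!\kk$ on $X$ and on this complement. We may then cut them into locally closed pieces.

\emph{Step 1: adding Borel factors.}
Call the factors $A_i^{\pm1}$, $A_i'^{\pm1}$, $c_i$, $h_j^{\pm1}$ (for $j<m$) and $S_{j,2i}$ of \eqref{eq:rel} \emph{letters}. Define $\hat X$ by erasing all other factors and inserting an arbitrary element of $B$ in each gap between cyclically consecutive letters. A gap \emph{belongs} to $j<m$ if it lies between $h_j$ and $h_j^{-1}$, and to $m$ otherwise. Define $\hat X\to\TT$ by multiplying the diagonal parts of the gap variables belonging to each $j$.

We claim that $\hat X$ is isomorphic over $\TT$ to the product of $X$ with copies of $T$ and $U$, in a way which preserves the Bruhat cell of each letter. First use the identities
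\begin{gather*}
Ab_1A'b_2A^{-1}b_3A'^{-1}=\big[A(b_3b_2)^{-1},\ b_3b_2b_1A'b_3^{-1}\big]\,b_3b_2b_1,\\
h(\cdots)b\,h^{-1}=(hb^{-1})\,b(\cdots)\,(hb^{-1})^{-1}.
\end{gather*}
Next move elements of $B$ to the right across each commutator, each $c_i$ and each bracket $h_j(\cdots)h_j^{-1}$, by conjugating that factor. Finally move elements of $T$ to the left across the Stokes letters. Each move is an invertible substitution which merges a gap variable into another gap belonging to the same $j$. At the end we recover \eqref{eq:rel}, and the merged variables are unconstrained. This proves the claim, and we may replace $X$ by $\hat X$.

\emph{Step 2: torus symmetries.}
Fix the Bruhat cell $BvB$ of each letter. Factor the letter as $b\dot vb'$, where $b,b'\in B$ depend algebraically on it and inverse letters have inverse factorizations. Absorb $b$ and $b'$ into the neighbouring gaps. The stratum becomes the product of the space of letters with
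\[
O=\{(b_1,\dots,b_p)\in B^p:\dot v_1b_1\cdots\dot v_pb_p=1\}.
\]
The map to $\TT$ is the product of a map on each factor.

For each letter there is an action of $T$ on $O$. The element $s$ multiplies the preceding gap by $s$ on the right, and the following gap by $v^{-1}(s)^{-1}$ on the left. Suppose that these gaps belong to $j$ and $j'$. This action covers translation by the subtorus of $\TT$ whose cocharacters are spanned by
\[
\mathbf e_{j,\,i}-\mathbf e_{j',\,v^{-1}(i)}\qquad(i\in[n]).
\]
So the support of each constituent from this stratum is stable under that subtorus.

Suppose that such a support is a coset of $\TT_\Pi$. Then $(j,i)$ and $(j',v^{-1}(i))$ always lie in the same block. The letters $h_j$ show that $\Pi$ is balanced. If $\Pi$ is standard, then each $v$ preserves the intervals. Hence all letters lie in $P$, and the stratum lies in $\bigsqcup X_\gamma^+$. With Lemma \ref{lem:braid}, this proves the statement about the cone.

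\emph{Step 3: the constituents are constant on cosets.}
Choose $s_i\in C_i\cap T$. By Springer theory, a shift of $\kk_{C_i}$ is a summand of the pushforward of $\kk$ along the proper map $G\times_Bs_iU\to G$. So we may replace $C_i$ by $G\times_Bs_iU$, and Step 1 still applies. Over a Bruhat cell of $G/B$ we have $c_i=u'\dot vs_iu\dot v^{-1}u'^{-1}$, with $u\in U$ and with $u'\in U$ parametrizing the cell. Similarly, write each Stokes letter as $\dot v_0u\dot v_0^{-1}$, where $v_0$ is the longest element.

Absorb the $u'$ into the gaps, and treat $A_i,A_i',h_j$ as in Step 2. The diagonal contributions of inverse letters cancel. So the map to $\TT$ factors through the projection onto a direct factor
\[
\{n_1b_1\cdots n_pb_p=1\}.
\]
Here the $n_i$ are fixed monomial matrices, and each $b_i$ is either a gap variable or ranges over $U$. The last variable $b_p$ is a gap belonging to $m$, and we solve for it.

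Move the diagonal part $s$ of each other gap variable to the far left. It becomes a free coordinate. It contributes $s$ to its own factor of $\TT$, and a permutation of $s^{-1}$ to the $m$-th factor. What remains is the variety
\[
\{(u_i)\in U^{p-1}:n_1u_1\cdots u_{p-1}n_p\in B\},
\]
with the map given by the diagonal part of the product.

Deodhar's decomposition cuts this variety into pieces $\mathbb A^e\times\Gm^{e'}$, on which the diagonal part is a constant times a product of coroots evaluated at the $\Gm$-coordinates. To recall why, expand the $n_i$ into simple reflections. Multiplying an element of $UnU$ by $u_\alpha(c)\dot\sigma_\alpha$ gives an element of $Un\dot\sigma_\alpha U$, either for all $c$ or for a single value $c_0$. In the second case, for $c\neq c_0$, the product lies in $Un\,\alpha^\vee(\pm(c-c_0))U$.

Thus each piece maps to $\TT$ by the projection onto a torus factor, followed by a translate of a homomorphism. The image of this homomorphism on cocharacters is spanned by differences of basis vectors. So it is a split surjection onto some $\TT_\Pi$. The pushforward from the piece is therefore a sum of shifts of the constant sheaf on a coset.
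\end{proof}

For each splitting $\gamma$, choose a point $\eta_\gamma\in\Sigma_\gamma$ which lies in $\Sigma_{\gamma'}$ only when $\Sigma_\gamma\subset\Sigma_{\gamma'}$. It is generic in each block.

\begin{cor}\label{cor:mult}
The multiplicity of $\kk_\Sigma$ in $F$ is the sum of the characters of the stalks $q^{c_\gamma}(F_\gamma)_{\eta_\gamma}$ over all $\gamma$ with $\Sigma_\gamma=\Sigma$. At any generic point $\xi$, the stalk $F_\xi$ has cohomology $H^*_\TT(\tau^{-1}(\xi))$, whose character is $\ch H^*(M)/(1-q)$.
\end{cor}

\begin{proof}
Let $\Sigma$ be a coset of $\TT_\Pi$, where $\Pi$ has at least two blocks. By Proposition \ref{prop:const}, $\kk_\Sigma$ has the same multiplicity in $F$ as in the sum of the $q^{c_\gamma}F_\gamma$ with partition $\Pi$. By induction on $n$, the only constituent of $F_\gamma$ whose support contains $\eta_\gamma$ is $\kk_{\Sigma_\gamma}$. This gives the first claim for $\Sigma\neq\Sigma_0$.

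It follows that the only constituent of $F$ whose support contains a generic point $\xi$ is $\kk_{\Sigma_0}$. This gives the first claim for $\Sigma_0$, and it shows that $F$ is lisse near $\xi$. So the stalk at $\xi$ is a shift of the costalk, which satisfies base change. Since $\tau$ is smooth there, the stalk is the equivariant cohomology of the fibre.
\end{proof}

\subsection{The recursion on the rank}

For a generic $\xi$, choose a graded retraction of $E_\xi$ onto $H^0(\Sigma_0,E)$. Restriction to $\xi$, followed by this retraction, defines a map
\[
\ev\colon\Phi(X)\to H^*(F_\xi)\otimes H^0(\Sigma_0,E).
\]

\begin{theorem}\label{thm:B}
The map $\ev$ is surjective, and
\begin{equation}\label{eq:B}
\ch\Phi(X)=\sum_\gamma q^{c_\gamma}\prod_{I}\frac{\ch H^*(M_I)}{(1-q)(1-t^{-1})} .
\end{equation}
The sum runs over all splittings, and the product over the blocks of $\gamma$.
\end{theorem}

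\begin{proof}
We use induction on $n$. For a proper splitting $\gamma$, put $\Phi(X_\gamma)=\bigotimes_I\Phi(X_I)$. The inductive hypothesis gives a surjection
\[
\ev_\gamma\colon\Phi(X_\gamma)\to Q_\gamma:=H^*\big((F_\gamma)_{\eta_\gamma}\big)\otimes H^0(\Sigma_\gamma,E).
\]
By \eqref{eq:E} and Corollary \ref{cor:mult}, $\ch Q_\gamma$ is the product in \eqref{eq:B}. Lift $Q_\gamma$ to a bigraded subspace of $\Phi(X_\gamma)$. Put $Q=\bigoplus q^{c_\gamma}Q_\gamma$, with the sum over proper $\gamma$. When $n=1$ we have $Q=0$.

\emph{A lower bound.}
We claim that $\sum\iota_\gamma\colon Q\to\Phi(X)$ is injective. The argument is a triangularity of the kind used by Efimov \cite{Ef} for cohomological Hall algebras.

The map $\ev_\gamma\pi_\gamma\iota_{\gamma'}$ factors through the stalk of $F_{\gamma'}\otimes E$ at $\eta_\gamma$. So it vanishes unless $\Sigma_\gamma\subset\Sigma_{\gamma'}$. It also vanishes if the two cosets are equal and $\gamma\ne\gamma'$. For $\gamma=\gamma'$ it is $\ev_\gamma$ followed by multiplication by the Euler class of the repelling bundle, on the equivariant cohomology of the fibre of $X_\gamma$ over $\eta_\gamma$. A subtorus of $\TT$ acts trivially on this fibre and with nonzero weights on the bundle. So the Euler class is not a zero divisor \cite[Proposition 13.4]{AB}.

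Given a nonzero element of $Q$, choose a nonzero component $\gamma$ for which $\Sigma_\gamma$ is maximal. Then $\ev_\gamma\pi_\gamma$ does not kill its image. This proves the claim. Moreover the image of $Q$ lies in $\ker\ev$, since $\xi$ lies in no proper $\Sigma_\gamma$.

\emph{An upper bound.}
For a complex $F'$ on $\TT$, define $J(F')$ by the exact triangle
\[
J(F')\to\RG(\TT,F'\otimes E)\to F'_\xi\otimes H^0(\Sigma_0,E).
\]
The functor $J$ is exact. It kills $\kk_{\Sigma_0}$, and it sends $\kk_{\Sigma_\gamma}$ to $H^0(\Sigma_\gamma,E)$ for proper $\gamma$. Filter $F$ by its perverse truncations and their composition series. Only finitely many steps contribute to any one degree. By Corollary \ref{cor:mult}, the dimension of $H^*J(F)$ in each bidegree is at most that of $Q$, which is finite.

\emph{Comparison.}
The space $H^*J(F)$ surjects onto $\ker\ev$, which contains a copy of $Q$. So the two bounds agree, and $H^*J(F)\cong\ker\ev\cong Q$. In particular $H^*J(F)\to\Phi(X)$ is injective. The connecting map of the triangle therefore vanishes. So $\ev$ is surjective and \eqref{eq:B} holds.
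\end{proof}

\subsection{Proof of the main theorem}

Put
\[
p_I=\frac{z^{2-d_I}\ch H^*(M_I)}{(1-q)(1-t^{-1})}.
\]
Theorems \ref{thm:A} and \ref{thm:B}, together with \eqref{eq:codim}, give
\[
\langle\Omega(z^{-1},w^{-1}),h_\mu\rangle=\sum_\gamma\prod_Ip_I .
\]
A splitting is the same thing as an unordered factorization of $\prod_i\mathbf x_i^{\mu^i}$ into nonconstant monomials, each having equal degree in all alphabets. The factors are distinct, because the monomial is multilinear in the last alphabet. Expanding $\Omega=\exp(\log\Omega)$ therefore gives the same identity, with each $p_I$ replaced by the corresponding coefficient of $\log\Omega(z^{-1},w^{-1})$. By induction on $n$ the two families agree. Hence
\begin{equation}\label{eq:final}
\ch H^*(M)=z^d\,\HH(z^{-1},w^{-1}).
\end{equation}

By Poincar\'e duality, the left side of Theorem \ref{thm:main} is $(\mathsf q\mathsf t^2)^d$ times the value of \eqref{eq:final} at $w=\mathsf q^{1/2}$ and $z=-\mathsf t^{-1}\mathsf q^{-1/2}$. The dimension $d$ is even. Transposing partitions shows that $\HH$ is symmetric in its two arguments. This proves Theorem \ref{thm:main}.\qed

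\section{Numerical consequences}\label{sec:num}

\begin{cor}
Let $M$ be a generic wild character variety as in \S\ref{ss:formula}.
\begin{enumerate}
\item $\HH(-z,w)$ is a polynomial with nonnegative integer coefficients.
\item The Poincar\'e polynomial of $M$ is $\mathsf t^d\,\HH(-\mathsf t^{-1},1)$. If $g=0$, the odd cohomology of $M$ vanishes.
\item All weights are even, and $\dim\gr^W_{d-2i}H^j(M)=\dim\gr^W_{d+2i}H^{j+2i}(M)$.
\item The mixed Hodge polynomial depends only on $g$, on $r=\sum r_j$, and on the multiset of partitions $\mu^1,\dots,\mu^{k+m}$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq:final}, $\HH(-z,w)=\sum\dim\gr^W_iH^j(M)\,z^{d-j}w^{i-j}$. Since $M$ is smooth and affine, only terms with $j\le d$ and $j\le i$ occur. The remaining claims follow from the shape of $\Omega$. It is invariant under $z\leftrightarrow w$ and under $(z,w)\mapsto(-z,-w)$. For $g=0$ it is a function of $z^2$ and $w^2$.
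\end{proof}

Finally we return to torus links. Let $\mathsf F_n(q,t)$ be the Poincar\'e series of the Hochschild degree zero homology of the $(n,n)$ torus link, as computed in \cite{EH}, and put $\mathsf F_0=1$. Let $\HH_n$ be the polynomial $\HH$ for rank $n$ connections on the sphere with a single pole, of order three. Thus $g=k=0$, $m=1$ and $r=2$.

\begin{cor}\label{cor:links}
We have
\[
\sum_{n\ge1}\HH_n\frac{u^n}{n!}=(q-1)(1-t)\log\sum_{n\ge0}\frac{\mathsf F_n(q,t)}{(t-1)^n}\,\frac{u^n}{n!}.
\]
So the series $\mathsf F_n$ determine the mixed Hodge polynomials of these varieties.
\end{cor}

\begin{proof}
By \cite{GH,Ha1}, $\mathsf F_n/(1-t)^n$ is the equivariant Euler characteristic of $\cP\otimes\cO(1)$. Localization with the weights \eqref{eq:wts} shows that this equals $(-1)^n\langle\Omega,h_1^n\rangle$. The last sentence follows from Theorem \ref{thm:main}.
\end{proof}

\appendix
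\section{Small cases}

\begin{example}
Let $n=2$ and let all $C_i$ be regular. With $p=k+m$,
\[
\frac{\HH}{(z-w)^{2g}}=\frac{q^r(1+q)^p(z^3-w)^{2g}}{(q^2-1)(q-t)}+\frac{t^r(1+t)^p(z-w^3)^{2g}}{(q-t)(1-t^2)}-\frac{2^{p-1}(z-w)^{2g}}{(q-1)(1-t)} .
\]
For $g=0$ and $(p,r)=(1,3),(2,2),(3,1)$ this gives $1+q+t$, $2+q+t$ and $3+q+t$. The second Betti numbers are $2$, $3$ and $4$. These are the known values for the surfaces of Painlev\'e II, of Painlev\'e III and IV, and of Painlev\'e V.
\end{example}

\begin{example}
The series $\mathsf F_1,\mathsf F_2,\mathsf F_3$ are listed in the introduction of \cite{EH}. Substituting them in Corollary \ref{cor:links} gives $\HH_1=\HH_2=1$ and $\HH_3=2+q+t$. The last variety is the rank three realization of the Painlev\'e IV surface, in agreement with the previous example.
\end{example}

\end{document}
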